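\documentclass[11pt,twoside]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathtools,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{MT}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{{\mathbb R}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\CP}{{\mathbb{CP}}}
\newcommand{\W}{\wedge}
\newcommand{\f}{\varphi}
\newcommand{\G}{{\rm G}}
\newcommand{\SU}{{\rm SU}}
\newcommand{\SO}{{\rm SO}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\ep}{\varepsilon}
\newcommand{\vt}{\vartheta}
\numberwithin{equation}{section}

\title[Non-uniqueness for the Laplacian flow]{Non-uniqueness and change of topology for the Laplacian flow of closed G$_{\mathbf2}$-structures}
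\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that the Laplacian flow of closed G$_2$-structures has no unique continuation through singularities. We construct a smooth solution on a compact 7-manifold which becomes singular at a single point, and then continues as a smooth solution on either of two compact manifolds with different Betti numbers. The torsion remains bounded before and after the singular time.
\end{abstract}
\maketitle

\section{Introduction}
A $\G_2$-structure on a 7-manifold is given by a positive 3-form $\f$, and it determines a Riemannian metric $g_\f$. When $\f$ is {\em closed}, its intrinsic torsion reduces to the 2-form $\tau=d^*\f$, and the scalar curvature of $g_\f$ equals $-\frac12|\tau|^2$. If $\tau$ vanishes, the holonomy of $g_\f$ is contained in $\G_2$.

Much of the interest in closed $\G_2$-structures comes from the hope of deforming them into torsion-free ones by means of Bryant's {\em Laplacian flow} \cite{Bry}
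\[
\partial_t\f=\Delta_\f\f=d\tau,\qquad d\f=0.
\]
On a compact manifold, a smooth solution exists for a short time and is unique \cite{BrXu}. Homogeneous examples, such as those found by Fino and Raffero on non-solvable Lie groups \cite{FiRa}, reduce the flow to a system of ODEs. In general, singularities are expected, and any use of the flow for the existence problem requires a way to go past them.

For three-dimensional Ricci flow, the continuation through singularities is unique by the work of Bamler and Kleiner \cite{BaKl}. Angenent and Knopf showed that uniqueness fails for certain non-compact Ricci flows of higher dimension \cite{AnKn}. For the Laplacian flow, Haskins, Juneman and Nordstr\"om found asymptotically conical shrinkers and expanders \cite{HaNo,HJN}, which are non-compact candidates for the formation and resolution of singularities.

One may hope for better behaviour when the torsion is bounded. Lotay and Wei asked whether this condition rules out singularities altogether \cite{LoWe}. It does so for the hypersymplectic flow \cite{FiYa} and under integral bounds on the Weyl tensor \cite{LLZ}, and it gives a pseudolocality theorem \cite{HeYa}.

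Here we prove that uniqueness through singularities fails on compact manifolds, even with bounded torsion, and that the initial datum does not determine the topology at later times.

We denote by $\F=\SU(3)/T^2$ the flag manifold and by $\cC$ the torsion-free $\G_2$-cone over it. By a {\em conifold} we mean a compact space $M^\circ\cup\{o\}$ with a closed $\G_2$-structure on the manifold $M^\circ$ which is asymptotic to $\cC$ at the point $o$.

\begin{MT}
Let $k\geq5$ be an odd integer. There exist compact 7-manifolds $M_1,M_2,M_3$ with
\[
b_2(M_2)=b_2(M_1)+1=b_2(M_3)+1,
\]
a conifold $(M^\circ\cup\{o\},\f_*)$, and smooth solutions of the Laplacian flow
\[
\f_1(t)\mbox{ on }M_1,\quad t\in(-\ep,0),\qquad\quad \f_i(t)\mbox{ on }M_i,\quad t\in(0,\ep),\quad i=2,3,
\]
with the following properties.
\begin{enumerate}[i)]
\item As $t\to0$, each solution converges to the conifold in the Gromov-Hausdorff sense. Moreover, there are embeddings $\jmath_i:M^\circ\to M_i$ with open dense image such that $\jmath_i^*\f_i(t)\to\f_*$ in $C^\infty_{\rm loc}$.
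\item For both $i=2$ and $i=3$, the forms $\jmath_1^*\f_1$, $\f_*$ and $\jmath_i^*\f_i$ fit together into a smooth solution on $M^\circ\times(-\ep,\ep)$.
\item The torsion of all three solutions is uniformly bounded.
\item For each solution, $\sup|{\rm Rm}|$ is comparable to $|t|^{-2k}$, and the blow-up at this scale is the Bryant-Salamon structure on $\Lambda^2_-\CP^2$.
\end{enumerate}
\end{MT}

Thus, any notion of weak solution that admits flows with bounded scalar curvature and one singular space-time point has non-unique solutions for some smooth compact initial data. By iii) and iv), a torsion bound does not give a smooth extension either. Our initial data are tuned in finitely many directions, and we do not know whether non-uniqueness occurs for generic data. We also do not know the long-time behaviour of the two continuations.

The mechanism is the following. As emphasized by Atiyah and Witten \cite{AtWi}, the cone $\cC$ has three smoothings, each isomorphic to the manifold of Bryant and Salamon \cite{BrSa}. They correspond to three vectors $\e_1,\e_2,\e_3$ at $120^\circ$ in a plane. Small invariant perturbations of $\cC$ are described by a function $v$ with values in this plane, which solves the radial heat equation of $\R^3$. The $i$-th smoothing can be inserted at the vertex when $\langle v(0,t),\e_i\rangle<0$. If $v(0,t)$ is a positive multiple of $t^{3k}\e_1$, this holds for $i=1$ when $t<0$, and for both $i=2$ and $i=3$ when $t>0$.

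The idea of matching a shrinking static solution with a high eigenmode on its asymptotic cone goes back to Vel\'azquez \cite{Vel}. It was used by Stolarski for mean curvature flow with bounded mean curvature \cite{Sto}, and our ansatz resembles that of del Pino, Musso and Wei \cite{DMW}. The realization of a local model on a compact manifold by tuning finitely many modes follows the strategy of \cite{Sto2}. Singular Ricci flows with bounded scalar curvature were recently constructed in high dimension \cite{OAI}.

In sections $\S$\ref{SPre} and $\S$\ref{SInv}, we fix a gauge and describe the invariant structures on the cone. The manifolds $M_i$ are constructed in section $\S$\ref{SCpt}. Approximate solutions are obtained in section $\S$\ref{SApp}, and they are corrected in section $\S$\ref{SEx} using the linear theory of section $\S$\ref{SLin}. The theorem results from propositions \ref{conifold}, \ref{approx} and \ref{exact}.

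\section{Closed $\G_2$-structures and the Laplacian flow}\label{SPre}
We use the conventions of \cite{Bry}. The following algebraic fact is standard (see e.g.~\cite{Don}).

\begin{lemma}\label{triple}
Let $e^1,e^2,e^3$ be a coframe of $\R^3$, and let $\sigma_1,\sigma_2,\sigma_3$ be 2-forms on $\R^4$. The 3-form $c\,e^{123}+\sum e^i\W\sigma_i$ is positive if and only if the matrix $(\sigma_i\W\sigma_j)$ is definite and $c$ has a certain sign, which is a locally constant function of the triple.
\end{lemma}

We need the DeTurck trick of \cite{BrXu} at the level of 2-forms. We put $\tau(\f)=d^*_\f\f$, and we denote by $\star$ any bilinear contraction defined by $\f$.

\begin{lemma}\label{gauge}
Let $\f$ be a closed $\G_2$-structure. There is a vector field $Y(\theta)$, linear in $\nabla\theta$ and $\tau\star\theta$, such that for every small 3-form $\theta$
\[
\tau(\f+\theta)+\iota_{Y(\theta)}(\f+\theta)\equiv\tau-d^*\theta+\tau\star\theta+Q(\theta)
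\]
modulo exact forms. Here $Q(\theta)=Q_1(\theta)\nabla\theta+Q_2(\theta)\tau$, where $Q_1$ and $Q_2$ are universal smooth functions vanishing at $\theta=0$ to first and second order, respectively.
\end{lemma}
\begin{proof}
Write $\pi_1\theta=h\f$ and $\pi_7\theta=*(\gamma\W\f)$. The linearization of $\f\mapsto*_\f\f$ is $*(\frac43\pi_1+\pi_7-\pi_{27})$. Hence, that of $\tau$ is $-d^*\theta+d^*(\frac73\pi_1\theta+2\pi_7\theta)+\tau\star\theta$. Now
\[
d^*(h\f)=h\tau-\iota_{\nabla h}\f,\qquad d^*\pi_7\theta=-*(d\gamma\W\f)=d\gamma-3\pi_7d\gamma.
\]
We define $Y$ by $\iota_Y\f=\frac73\iota_{\nabla h}\f+6\pi_7d\gamma$. The remainder has the stated form, since $\tau(\f+\theta)$ is linear in $\nabla\f+\nabla\theta$ with coefficients depending smoothly on $\theta$, and $\nabla\f$ is linear in $\tau$.
\end{proof}

\section{Invariant structures on the cone and on its smoothings}\label{SInv}
The invariant 2-forms and 3-forms on $\F$ have bases $\omega_1,\omega_2,\omega_3$ and $\psi_+,\psi_-$ with
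\[
d\omega_i=\tfrac12\psi_+,\qquad d\psi_-=-2(\omega_1\W\omega_2+\omega_2\W\omega_3+\omega_3\W\omega_1),
\]
such that $\left(\sum f_i^2\omega_i,\,f_1f_2f_3(\psi_++\sqrt{-1}\,\psi_-)\right)$ is an $\SU(3)$-structure for all $f_i>0$ (cf.~\cite{ClSw,HaNo}). For $u\in\R^3$, put $\omega[u]=2\sum u_i\omega_i$. If $u=u(z)$ satisfies $\sum u_i=z>0$, and $q_i=u_i'$, then
\[
\f_u\coloneqq d\omega[u]=2\,dz\W\textstyle\sum q_i\omega_i+z\psi_+
\]
is a closed $\G_2$-structure exactly when all $q_i$ are positive. The cone $\cC$ corresponds to $u=\frac z3\one$, where $\one=(1,1,1)$. Its radial distance is $r=2z^{1/3}$.

There are three homogeneous fibrations $\F\to\CP^2$, and $\omega_i$ is an area form on the fibres of the $i$-th one. The classes of the three fibres are pairwise independent in $H_2(\F;\R)\cong\R^2$. Coning off the $i$-th fibre gives a vector bundle $X_i\cong\Lambda^2_-\CP^2$ with fibre norm $z$.

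We call a function $u(z)$ {\em regular} on $X_i$ if $\omega[u]$ is smooth there. On $X_1$, this means that $u_1/z^3$, $(u_2+u_3)/z$ and $u_2-u_3$ are smooth even functions. If moreover $u_1'''(0)>0$, then $\f_u$ is positive along the zero section.

Let $P=(q_1q_2q_3)^{1/3}$ and $m_i=z^{4/3}P/q_i$. For $\f_u$ we have $f_i^2=z^2/m_i$, and the radial arc length element is $2Pz^{-2/3}dz$. The identity $d{*\f_u}=\tau\W\f_u$ then gives
\begin{equation}\label{tau}
\tau=\sum\tau_i\omega_i,\qquad \tau_i=-\frac{q_i^2}{2P^3}\left(m_i'-4z^{1/3}P\right),\qquad\sum\frac{\tau_i}{q_i}=0.
\end{equation}
Define
\[
\cN_i(u)=\tfrac12\Big(\tau_i-q_i\sum_j\tau_j\Big),\qquad \Xi=-\tfrac12\Big(\sum_j\tau_j\Big)\partial_z,
\]
so that
\begin{equation}\label{Neq}
\omega[\cN(u)]=\tau+\iota_\Xi\f_u.
\end{equation}
Thus, $\partial_tu=\cN(u)$ is the Laplacian flow up to diffeomorphisms. If $\f_u$ is a smooth $\G_2$-structure on $X_i$, then $\sum\tau_j$ is odd. Hence, $\Xi$ is smooth and $\cN(u)$ is regular.

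The operator $\cN$ is unchanged when a constant is added to $u$, and $\cN\big(\lambda^3u(\cdot/\lambda^3)\big)=\lambda\,\cN(u)(\cdot/\lambda^3)$. Its linearization at the cone acts on functions with values in $\one^\perp$ as
\[
\tfrac94\,\partial_z\,z^{4/3}\partial_z=r^{-2}\partial_r\,r^2\partial_r\eqqcolon\Delta_3.
\]

Let $\e_i\in\one^\perp$ have $i$-th entry $1$ and the other entries $-\frac12$. Define $p(z)\in[0,1)$ by $z^{4/3}(1-p)p^{-2/3}=1$, and put
\[
q=\frac p{p+2},\qquad U=\int_0^zq\,dz,\qquad \bU=\frac z3\one+\left(U-\frac z3\right)\e_i.
\]
Then $p/z^2$ is smooth, even and positive, so $\bU$ is regular on $X_i$. We have $m_i-m_j=1$ for $j\ne i$, and \eqref{tau} gives $\tau=0$. This is the Bryant-Salamon structure. As $r\to\infty$,
\[
q=\tfrac13+O(r^{-4}),\qquad U=\tfrac z3-c_0+\tfrac43r^{-1}+O(r^{-5}),\qquad c_0=\int_0^\infty\left(\tfrac13-q\right)dz>0.
\]
These expansions, and those below, may be differentiated.

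By symmetry, the linearization $\cL$ of $\cN$ at $\bU$ preserves the line $\R\e_i$ and its orthogonal complement in $\one^\perp$. By \eqref{tau}, it acts on them as
\[
\cL^+V=-\tfrac32\,q\left(z^{4/3}H'(q)\,V'\right)',\qquad \cL^-V=\frac1{4q}\left(z^{4/3}p^{1/3}(p+2)\,V'\right)',
\]
respectively, where $H$ is $(1-p)p^{-2/3}$ regarded as a function of $q$.

\begin{lemma}\label{corr}
There are functions $V^\pm$, with $V^+/z^3$ and $V^-$ smooth and even, such that $\cL^+V^+=3U-3zU'$, $\cL^-V^-=1$, and
\[
V^+=-\tfrac{c_0}2r^2+\tfrac83r+O(r^{-1}),\qquad V^-=\tfrac16r^2+O(r^{-1}).
\]
\end{lemma}
\begin{proof}
Integrate each equation twice from $z=0$. This gives the stated parity. At infinity, the first integrand has the form $(c_1r^2+c_2r+O(r^{-2}))\,dr$, and the second has the form $(c_3r+c_4+O(r^{-2}))\,dr$. Hence, $V^\pm$ is a quadratic polynomial in $r$ up to $O(r^{-1})$. Its non-constant terms are found by applying $\Delta_3$, as $3U-3zU'=-3c_0+\frac{16}3r^{-1}+O(r^{-5})$. The constant term is removed by adding a multiple of $3U-3zU'\in\ker\cL^+$, or of $1\in\ker\cL^-$.
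\end{proof}

\section{A compact conifold}\label{SCpt}
In this section, we construct a closed $\G_2$-structure with a point modelled on $\cC$. We first produce a coassociative $\overline{\CP}{}^2$, and then we collapse it. Coassociative submanifolds are oriented so that their normal bundle is $\Lambda^2_+$.

Let $(Z,g)$ be a compact oriented Riemannian 4-manifold. Let $s$ be the fibre norm on $\Lambda^2_+Z$ for which the unit vectors are the forms $e^{01}+e^{23}$, with $(e^0,\ldots,e^3)$ an oriented orthonormal coframe. The unit sphere bundle carries the tautological 2-form $\sigma$ and the closed 2-form $\Theta=-d(\varpi_{01}+\varpi_{23})$, where $\varpi_{ij}=g(\nabla e_i,e_j)$. The form $\Theta$ is the sum of the vertical area form and a horizontal form.

By Lemma \ref{triple}, there is $\kappa\in(0,1)$, depending on $g$, such that
\begin{equation}\label{model}
\f_{g,\ell}=d\big(s\,\sigma-\ell(s)\,\Theta\big)
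\end{equation}
is positive for $s>0$ whenever $0<\ell'<\kappa$. We always take $\ell$ to be a positive multiple of $s^3$ near $s=0$. Then $\f_{g,\ell}$ is a closed $\G_2$-structure on the whole of $\Lambda^2_+Z$, and the zero section is coassociative.

The next lemma is an instance of Gromov's local flexibility \cite{Gro}.

\begin{lemma}\label{normal}
Let $Z$ be a compact coassociative submanifold for a closed $\G_2$-structure $\f$, and fix $g$, $\ell$ and $s_0>0$. Then $\f$ can be modified near $Z$ into a closed $\G_2$-structure for which a tubular neighbourhood of $Z$ is isomorphic to $(\{s\le s_0\},c\,\f_{g,\ell})$, for some $c>0$.
\end{lemma}
\begin{proof}
Suppose that two closed 3-forms pull back to zero on $Z$ and differ by at most $\delta$ at the points of $Z$. The radial homotopy formula writes their difference as $d\gamma$, with $|\gamma|\leq C\delta s$ near $Z$. Cutting off $\gamma$ at a small radius, we interpolate between them with an error $O(\delta)$. This preserves positivity when $\delta$ is small.

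In a suitable tubular neighbourhood, $\f$ agrees at the points of $Z$ with the model defined by the induced metric and $\ell=s^3/3$. Join the germ of this model to that of $\f_{g,\ell}$ by a path of models. Finitely many interpolations make $\f$ equal to $\f_{g,\ell}$ on some set $\{s\leq s_1\}$.

Finally, \eqref{model} depends only on $\ell'$. For small $c$, we may therefore replace $\ell$ by a function which equals $c\,\ell(s/c)$ for $s\le cs_0$, has derivative in $(0,\kappa)$, and has derivative $\ell'$ near $s_1$.
\end{proof}

To split a coassociative connected sum, we use an $\SO(4)$-invariant ansatz. The unit tangent bundle $T$ of $S^3$ carries an invariant 1-form $\eta$ and invariant 2-forms $\Omega_0,\ldots,\Omega_3$, described in Appendix \ref{appendix}. They satisfy
\[
d\eta=\Omega_3,\qquad d\Omega_0=0,\qquad d\Omega_1=2\eta\W\Omega_2,\qquad-\Omega_0^2=\Omega_1^2=\Omega_2^2=\Omega_3^2,
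\]
and $\Omega_i\W\Omega_j=0$ for $i\ne j$. Given functions $h>0$ and $\mu$ of two variables $\zeta>0$ and $\nu$, consider
\begin{equation}\label{so4}
\begin{split}
\f&=d\left(h\,d\nu\W\eta+\zeta\,\Omega_1+\mu\,\Omega_0\right)\\
&=h_\zeta\,d\zeta\W d\nu\W\eta+d\zeta\W(\Omega_1+\mu_\zeta\Omega_0)+d\nu\W(\mu_\nu\Omega_0-h\,\Omega_3)+2\zeta\,\eta\W\Omega_2.
\end{split}
\end{equation}
On the unit sphere $S^4$ with polar angle $\vt$, the model \eqref{model} has this form, with
\begin{equation}\label{round}
\zeta=\tfrac12s\sin^2\vt,\quad\nu=-e^{G}\cos\vt,\quad h=se^{-G},\quad\mu=\zeta-\ell,\quad\mbox{where }G=\int_0^s\frac{\ell'}s\,ds.
\end{equation}
By Lemma \ref{triple}, with the sign read off from this example, \eqref{so4} is positive if and only if
\begin{equation}\label{adm}
h_\zeta>0,\qquad\mu_\zeta^2+h^{-2}\mu_\nu^2<1.
\end{equation}

We call an interval in $\{\zeta=0\}$ an {\em edge of sign $\pm$} if $h$ and $\mu$ are smooth up to it and satisfy $h>0$, $h_\zeta>0$, $\mu_\zeta=0$ and $\mu_\nu=\pm h$ there. In \eqref{round}, the interval $|\nu|\le1$ corresponds to the zero section. The intervals $\nu<-1$ and $\nu>1$ correspond to the fibres over the poles, and they are edges of sign $+$ and $-$, respectively.

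We use two facts proved in Appendix \ref{appendix}. First, a diffeomorphism of $T$ changes $\mu$ into $-\mu$ in \eqref{so4}. Second, along any edge, \eqref{so4} extends to a smooth $\G_2$-structure after collapsing $T$ onto a 2-sphere, in a way that depends only on the sign of the edge.

\begin{lemma}\label{split}
Let $Z=Z'\#Z''$ be a compact coassociative submanifold for a closed $\G_2$-structure on $N$. A neighbourhood $S^3\times B^4\subset N$ of the neck of $Z$ can be replaced by another compact piece, so that the new manifold has a closed $\G_2$-structure with disjoint coassociative submanifolds $Z'$ and $Z''$. They agree with $Z$ outside the new piece, and each is met transversally in one point by a 3-sphere.
\end{lemma}
\begin{proof}
Choose a metric on $Z$ for which the neck is a neighbourhood of the band $\{|\cos\vt|\le\frac12\}\subset S^4$, and choose $\ell$ with $\ell'$ constant for large $s$. By Lemma \ref{normal}, it is enough to modify \eqref{model} on a compact set. We work in the strip $\{|\nu|\le\frac12\}$, which lies over the band, and we denote by $(h_0,\mu_0)$ the data \eqref{round}. As $\zeta\to\infty$ in the strip,
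\begin{equation}\label{room}
h_0\to\infty,\qquad\mu_0/\zeta\to1-2\ell'\in(-1,1).
\end{equation}

Consider the following three germs along $\{\zeta=0\}$:
\[
(h_0,\mu_0)\mbox{ on }[-\tfrac12,2],\qquad(h_0,\,2\mu_0(0,2)-\mu_0)\mbox{ on }[-2,2],\qquad(h_0,\mu_0)\mbox{ on }[-2,\tfrac12].
\]
Each describes a smooth piece of $\Lambda^2_+S^4$. Place the intervals end to end. At both junctions, the values of $\mu$ agree and the edges have the same sign. Near a junction, reparametrize $\nu$ so that $h=1$ on the edge. The two functions $\mu$ then differ by $O(\zeta^2)$. Hence, interpolating $h$ and $\mu$ with a cut-off function of $\nu$ gives again an edge.

Reparametrize the whole interval by $[-\frac12,\frac12]$, without changing $\nu$ near the endpoints. We obtain data $(h_1,\mu_1)$ which satisfy \eqref{adm} for $0<\zeta\le2\zeta_0$, for some $\zeta_0>0$, and which equal $(h_0,\mu_0)$ near the sides $\nu=\pm\frac12$.

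By \eqref{room}, there is a function $\mu$ on the strip with $|\mu_\zeta|<1$, equal to $\mu_1$ for $\zeta\le\zeta_0$, and equal to $\mu_0$ near the sides and for large $\zeta$. Again by \eqref{room}, there is a function $h_2$ with $\partial_\zeta h_2>0$ such that
\begin{enumerate}[$\bullet$]
\item $h_2\ge h_1$ for $\zeta\le\zeta_0$, with equality for small $\zeta$;
\item $h_2\ge h_0$ for $\zeta\ge\zeta_0$, with equality for large $\zeta$;
\item $h_2(\zeta_0,\cdot)$ is as large as we wish.
\end{enumerate}
Interpolate between $h_2$ and $h_0$ by a cut-off function of $\nu$, in the region near the sides where $\mu=\mu_0$ and $h_1=h_0$. The second inequality in \eqref{adm} improves when $h$ increases. Hence, the resulting pair $(h,\mu)$ satisfies \eqref{adm} everywhere.

The zero sections of the first and third pieces cap off the two halves of $Z$. At each junction, two polar fibre discs are glued into a 3-sphere, which meets the corresponding cap once.
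\end{proof}

\begin{proposition}\label{conifold}
There is a conifold $(M^\circ\cup\{o\},\f_0)$ isomorphic to $\cC$ near $o$, such that the compact manifolds $M_i$, obtained by replacing a neighbourhood of $o$ with one of the zero section of $X_i$, satisfy $b_2(M_2)=b_2(M_1)+1=b_2(M_3)+1$.
\end{proposition}
\begin{proof}
A generic Weierstrass fibration over the blow-up $Z=\CP^2\#\overline{\CP}{}^2$ of the projective plane is a smooth projective threefold with trivial canonical bundle. It contains $Z$ as the zero section. Let $\omega$ be a K\"ahler form and $\Omega$ a holomorphic volume form on it. Its product $N$ with a circle has the closed $\G_2$-structure $dx\W\omega+{\rm Re}\,\Omega$, and $Z$ is coassociative with its complex orientation.

Lemma \ref{split} gives a compact manifold $M_2$ with a coassociative $Z''=\overline{\CP}{}^2$. Apply Lemma \ref{normal} to $Z''$ with the Fubini-Study metric. Near $Z''$, the structure is now $\SU(3)$-invariant, of the form $\f_u$ on $X_2$. Put $M^\circ=M_2\smallsetminus Z''$, and change the positive functions $q_i$, keeping $\sum q_i=1$, so that they equal $\frac13$ near $z=0$. This defines $\f_0$.

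Let $F_i\in H_2(M^\circ;\R)$ be the class of the $i$-th fibre of $\F$, so that $H_2(M_i;\R)=H_2(M^\circ;\R)/\R F_i$. Since a 3-sphere meets $Z''$ once, $F_2=0$. On the other hand, $[\omega]$ extends from $N\smallsetminus(S^3\times B^4)$ to $M_2$, because $H^2(S^3\times S^3)=0$. It is nonzero on the exceptional curve, which generates $H_2(Z'')$. Hence, the kernel of $H_2(\F;\R)\to H_2(M^\circ;\R)$ is one-dimensional, and $F_1,F_3\neq0$.
\end{proof}

\section{Approximate solutions}\label{SApp}
From now on, we treat two cases together. In the {\em incoming} case, $i=1$ and $t\in I=[-\ep,0)$. In the {\em outgoing} case, $i\in\{2,3\}$ and $t\in I=(0,\ep]$. We write $M=M_i$ and $\e=\e_i$. The number $\ep$ is small, and the constants implicit in $\lesssim$, $\approx$ and $O$ do not depend on it.

We first choose an $\one^\perp$-valued solution $\Psi(r,t)$ of $\Psi_t=\Psi_{rr}$ on $r\geq0$, so that $\Psi/r$ solves the linearized flow on the cone. Put $A(t)=\Psi(0,t)$ and $B(t)=\Psi_r(0,t)$, and define $\lambda(t)$ by
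\[
B=-c_0\lambda^3\e+B^\perp,\qquad B^\perp\perp\e.
\]
To match $\Psi/r$ with the expansion of $\lambda^3\bU(z/\lambda^3)$, we require
\begin{equation}\label{match}
\lambda\approx|t|^k,\qquad A=\tfrac43\lambda^4\e+O(|t|^{6k-1}).
\end{equation}
In the incoming case, we take the polynomial
\[
\Psi^-=\sum_{j\ge0}\left(c_0\,\partial_t^j(t^{3k})\frac{r^{2j+1}}{(2j+1)!}+\frac43\,\partial_t^j(t^{4k})\frac{r^{2j}}{(2j)!}\right)\e_1.
\]
Since $k$ is odd, $\lambda=|t|^k$ and \eqref{match} holds.

For $t>0$, let $\Gamma_n$ be the solution of the heat equation on the half-line with zero initial value and boundary value $t^n$. It has the form $t^n\gamma_n(r/\sqrt t)$, with $\gamma_n$ smooth and rapidly decreasing. In the outgoing case, we take
\[
\Psi^+=\Psi^-+\tfrac43\,\Gamma_{4k}\,(2^{-4/3}\e-\e_1)+c\,\Gamma_{5k-1/2}\,\e.
\]
Put $\delta=t^{k-1/2}$. Since $\langle\e_1,\e\rangle=-\frac12|\e|^2$, we get
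\[
\lambda^3=t^{3k}\left(\tfrac12+c_1\delta+c_2\delta^2\right),\qquad A=t^{4k}\left(\tfrac43\,2^{-4/3}+c\,\delta\right)\e,
\]
where $c_1$ does not depend on $c$. Hence, \eqref{match} holds for a suitable $c$. Notice that this works for both $i=2$ and $i=3$, and that $\Psi^+=\Psi^-$ at $t=0$.

Extend $z$ to a smooth positive function on $M^\circ$, bounded below away from the conical region. Define on $M\times I$ the weights
\[
\rho=(z^2+t^{6k})^{1/6},\qquad R=(\rho^2+|t|)^{1/2}.
\]
The first is the local length scale, and the second is the parabolic distance from the singular point. They satisfy
\begin{equation}\label{weights}
R^{2k}\lesssim\rho\le R.
\end{equation}
Let $\chi$ be a smooth function equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. For a small fixed $z_1$, put $\chi_0=1-\chi(z/z_1)$ and
\[
\f^{\rm ref}=\f_0+d\left(\chi_0\,\omega\left[\lambda^3\bU(z/\lambda^3)-\tfrac z3\one\right]\right).
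\]
This extends smoothly to $M$. Using its metric, we write $S=O(w)$ for a tensor $S$ if $|\nabla^l\partial_t^jS|\le C_l\,w\,\rho^{-l}R^{-2j}$ for all $l\ge0$ and $j=0,1$.

\begin{definition}\label{defapp}
An {\em approximate solution of order $b$} is a smooth family $\f(t)$, $t\in I$, of closed $\G_2$-structures on $M$, together with a vector field $\Xi$ and a 2-form $f$, such that
\begin{enumerate}[a)]
\item $\partial_t\f=d(\tau+\iota_\Xi\f+f)$;
\item $\f-\f^{\rm ref}=O(\rho^{3/2})$, $\ \tau,\Xi=O(\rho^{1/2})$, and $\partial_t\f=O(\rho^{-1/2})$;
\item $f=O(R^b\rho^{-3})$;
\item $f\to0$ on $M^\circ$ as $t\to0$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{approx}
Let $4\le b\le12k-4$, and let $\beta_0$ be a 2-form on $M^\circ$ with $|\nabla^l\beta_0|\le C_l\,z^{(b-1-l)/3}$ for all $l$. Assume that
\[
\f_0+d\left(\chi_0\,\omega[\Psi^-(r,0)/r]\right)+d\beta_0
\]
is positive, which is the case for $\beta_0=0$. Then, on each of $M_1,M_2,M_3$, there is an approximate solution of order $b$ converging to this form on $M^\circ$ as $t\to0$.
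\end{proposition}
\begin{proof}
By the heat equation, $A+Br+\frac12\dot Ar^2+\frac16\dot Br^3$ is the cubic Taylor polynomial of $\Psi$ at $r=0$. Call the remainder $r\,\Pi$. Then
\begin{equation}\label{Pi}
\Delta_3\Pi=\partial_t\left(\Pi+\tfrac12\dot Ar+\tfrac16\dot Br^2\right).
\end{equation}
With $\xi=z/\lambda^3$, put
\[
u=\lambda^3\bU(\xi)+B^\perp+W,\qquad W=W_1+\chi(\xi)\,\Pi,\qquad W_1=\lambda^4\dot\lambda\,V^+(\xi)\,\e+\lambda^2V^-(\xi)\,\dot B^\perp.
\]
This function is regular. Let $\cL_\lambda$ be the linearization of $\cN$ at $\lambda^3\bU(\xi)$. By Lemma \ref{corr}, $\cL_\lambda W_1=\partial_t(\lambda^3\bU(\xi)+B^\perp)$. Hence
\[
E\coloneqq\partial_tu-\cN(u)=\partial_tW-\cL_\lambda(\chi\Pi)-\mathcal Q,
\]
where $\mathcal Q$ is the Taylor remainder of $\cN$, which is quadratic in $W$. In the estimates below, each of the first two time derivatives costs a factor $R^{-2}$. Indeed, the terms which are not polynomial in $t$ vanish to order at least $3k-1$ at $t=0$.

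On $\{\xi\le2\}$, we have $\rho\approx\lambda$ and $R^2\approx|t|$. There, $W$ and $\chi\Pi$ are bounded families of regular functions of $\xi$ multiplied by $\lambda^5/|t|$ and $\lambda^7/t^2$, respectively. By scaling, $E$ is such a family multiplied by $\lambda^5/t^2$.

On $\{\xi\ge2\}$, we have $\rho\approx r$. Homogeneity and \eqref{weights} give
\[
\Pi=O(R^{6k-4}r^4+R^{8k-4}r^3)=O(R^{6k-4}r^4).
\]
Lemma \ref{corr} and \eqref{match} give
\[
W_1=\tfrac12\dot Ar+\tfrac16\dot Br^2+O(R^{12k-2}r^{-1}),\qquad W=O(R^{6k-2}r^2).
\]
Using \eqref{Pi}, we see that $E$ is made up of the three terms
\begin{gather*}
\partial_tW-\Delta_3\Pi=O(R^{12k-4}r^{-1}),\qquad(\Delta_3-\cL_\lambda)\Pi=O(R^{8k}r^{-4}\cdot R^{6k-4}r^2),\\
\mathcal Q=O\left(r\,(R^{6k-2}r^{-1})^2\right).
\end{gather*}
All of them are $O(R^{12k-4}r^{-1})$.

Passing from a function to the associated 2-form introduces a factor $\rho^{-2}$. Therefore, in both regions,
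\[
\omega[E]=O(R^{12k-4}\rho^{-3}),\qquad\omega[W]=O(R^{6k-2}),\qquad\omega[\partial_tu]=O(R^{6k-2}\rho^{-2}).
\]
Moreover, $R^{6k-2}\lesssim\rho^{5/2}$. Thus, $\f_0+d(\chi_0\,\omega[u-\frac z3\one])$ is positive for small $z_1$ and $\ep$. Take $\Xi$ as in \eqref{Neq}, multiplied by $\chi_0$, and put $f=\chi_0\,\omega[\partial_tu]-\tau-\iota_\Xi\f$. Then $f=\omega[E]$ on $\{z\le z_1\}$, and a), b), c) hold.

It remains to adjust the limit and to obtain d). Let $\chi_1=\chi(z/|t|^{3/2})$, on whose support $z^{1/3}\approx\rho\approx R$. Adding $d\gamma$ to $\f$ replaces $f$ by
\[
f+\partial_t\gamma-\big(\tau(\f+d\gamma)-\tau(\f)\big)-\iota_\Xi d\gamma.
\]
We do this first with $\gamma=\chi_1\beta_0$, and then with $\gamma=-t\chi_1f|_{t=0}$. In both cases $\gamma=O(R^{b-1})$ and $\partial_t\gamma=O(R^{b-3})$, so b) and c) are preserved. The first step gives the prescribed limit, and the second gives d). Positivity for small $\ep$ follows from b) where $\rho$ is small, and from the hypothesis elsewhere.
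\end{proof}

\section{The linearized equation}\label{SLin}
Fix an approximate solution $\f(t)$. We study the operator on 2-forms
\[
L\beta=\partial_t\beta+\Delta\beta+K(d\beta),
\]
where $\Delta$ is the Hodge Laplacian of $g_{\f(t)}$ and $K=O(1)$ is a bundle map. We write $D=d+d^*$, and $\|\cdot\|$ denotes the $L^2$-norm. Notice that $|{\rm Rm}|\lesssim\rho^{-2}$, $|\nabla\rho|+|\partial_t\rho|\lesssim1$ and ${\rm Vol}\{\rho\le\delta\}\lesssim\delta^7$.

\begin{lemma}\label{hardy}
For all 2-forms on $M$, and uniformly in $t$,
\[
\|\nabla\beta\|+\|\beta/\rho\|\lesssim\|D\beta\|+\|\beta\|.
\]
\end{lemma}
\begin{proof}
On the cone, put $x=\log r$ and $\beta=r^2(dx\W\beta_1+\beta_2)$. Up to sign, two components of $rD\beta$ are
\[
S_1=\partial_x\beta_1+5\beta_1-d^*_\F\beta_2,\qquad S_2=\partial_x\beta_2+2\beta_2-d_\F\beta_1.
\]
For compactly supported $\beta$ and any function $y(x)$, integration over $\R\times\F$ gives
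\[
\int\big(\langle S_1,\beta_1\rangle-\langle S_2,\beta_2\rangle\big)e^{2y}=\int\big((5-y')|\beta_1|^2+(y'-2)|\beta_2|^2\big)e^{2y}.
\]
Take $e^y=r^{5/2}w$, where either $w=1$ or $w=\min(r,n)$, so that $y'\in[\frac52,\frac72]$. Together with the Weitzenb\"ock formula, we obtain
\begin{equation}\label{coneH}
\|w\nabla\beta\|+\|w\beta/r\|\le C\|wD\beta\|,
\end{equation}
with $C$ independent of $n$. By perturbation, \eqref{coneH} also holds far out on the end of the Bryant-Salamon manifold $X$.

We claim that $\|\nabla\beta\|+\|\beta/(1+r)\|\le C\|D\beta\|$ for all compactly supported $\beta$ on $X$. Otherwise, \eqref{coneH} and Rellich's lemma produce a form $\beta\ne0$ with $D\beta=0$ and $\nabla\beta,\ \beta/(1+r)\in L^2$. Applying \eqref{coneH} to $\beta$, cut off to the end, and letting $n\to\infty$, we get $\beta\in L^2$.

Integration from infinity now gives $\beta=d\gamma$ on the end, with $\gamma/r\in L^2$ by Hardy's inequality. Since $H^2_c(X)=0$ by the Thom isomorphism, $\beta$ has a global primitive which equals $\gamma$ far out. Integrating by parts, we obtain $\|\beta\|^2=0$, a contradiction.

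The inequality on $X$ is scale invariant. By b), it holds on the part of $M$ where $\rho$ is small. The lemma follows using G\aa rding's inequality on the rest of $M$.
\end{proof}

\begin{lemma}\label{energy}
Let $0<s\lesssim1$, put $w=e^{-\rho/s}$, and let $[t',t'']\subset I$ have length at most $s^2$. Then
\[
\sup_{[t',t'']}\|w\beta\|^2+\int_{t'}^{t''}\left(\|w\nabla\beta\|^2+\|w\beta/\rho\|^2\right)dt\lesssim\|w\beta\|^2(t')+\int_{t'}^{t''}\|w\rho\,L\beta\|^2dt.
\]
\end{lemma}
\begin{proof}
We have $\langle\Delta\beta,w^2\beta\rangle=\|D(w\beta)\|^2-\||\nabla w|\beta\|^2$, and $|\nabla w|+|\partial_tw|\lesssim w/s$. Differentiate $\|w\beta\|^2$ and apply Lemma \ref{hardy} to $w\beta$. The terms due to $K$ and to $\partial_tg=O(\rho^{-1/2})$ are absorbed by Young's inequality. This gives
\[
\frac d{dt}\|w\beta\|^2+c\left(\|w\nabla\beta\|^2+\|w\beta/\rho\|^2\right)\le Cs^{-2}\|w\beta\|^2+C\|w\rho\,L\beta\|^2,
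\]
and we conclude by Gronwall's lemma.
\end{proof}

In the incoming case, we need solutions which vanish to high order at the singular point. Put $s_j=2^{-j}$ and $t_j=-s_j^2$. Let $H_j$ be the Hilbert space of 2-forms on $M$ with the norm $\|e^{-\rho/s_j}\beta\|$ at time $t_j$. Let $T_j:H_j\to H_{j+1}$ be the solution operator of $L\beta=0$. Let $H$ be the space of 2-forms on $\cC$ with the norm $\|e^{-\rho}\beta\|$, where $\rho=z^{1/3}$ on $\cC$.

After parabolic rescaling by $s_j^{-1}$, the metrics, the function $\rho$ and the operator $L$ converge locally smoothly on $\cC\times[-1,-\frac14]$ to the cone metric, to $z^{1/3}$ and to $\partial_t+\Delta$. Choose compact annuli exhausting $\cC$ so slowly that the convergence is uniform on the $j$-th one. We identify $H_j$ unitarily with $H$ as follows. On the $j$-th annulus, we use the normalized dilation, corrected by a smooth bundle map tending to the identity. On the orthogonal complements, we use any unitary map.

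\begin{lemma}\label{limit}
The operators $T_j$ converge in norm to a compact operator $T_\infty$ on $H$.
\end{lemma}
\begin{proof}
Let $v_j\rightharpoonup v$ weakly in $H$, along any sequence of indices tending to infinity. Let $\beta_j$ be the corresponding rescaled solutions on $[-1,-\frac14]$. By Lemma \ref{energy} and interior estimates, a subsequence converges locally smoothly on $\cC\times(-1,-\frac14]$. The limit $\beta$ solves the heat equation with initial value $v$, and $e^{-\rho}\beta$, $e^{-\rho}\nabla\beta$, $e^{-\rho}\beta/\rho$ are square integrable in space-time.

Such a solution is unique. Indeed, the usual energy argument applies, since cut-off functions near the vertex have gradient $O(1/\rho)$. Hence, $\beta(-\frac14)$ defines, after dilation, a bounded linear function $T_\infty v$ of $v$.

We show that $T_jv_j\to T_\infty v$ strongly. No mass is lost at infinity, because the norm of $H_{j+1}$ has the weight $e^{-2\rho}$. Near the vertex, Lemma \ref{energy} gives, for $\delta\le\frac12$,
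\[
\|e^{-\rho/\delta}\beta_j\|^2(-\tfrac14)\lesssim\delta^{-2}\int_{-1/4-\delta^2}^{-1/4}\|e^{-\rho/\delta}\beta_j\|^2dt.
\]
By the uniform space-time bounds on $e^{-\rho}\beta_j$ and $e^{-\rho}\beta_j/\rho$, the right-hand side converges to the same expression for $\beta$. The latter is at most $C\int_{-1/4-\delta^2}^{-1/4}\|e^{-\rho}\beta/\rho\|^2dt$, which tends to zero with $\delta$. This proves strong convergence.

Now let $v_n\rightharpoonup v$, and choose $j_n\to\infty$ with $(T_{j_n}-T_\infty)v_n\to0$. Then $T_\infty v_n\to T_\infty v$, so $T_\infty$ is compact. Consequently, $(T_j-T_\infty)v_j\to0$ along every weakly convergent sequence, which gives convergence in norm.
\end{proof}

For $(x,t)\in M\times I$, consider the cylinder $B(x,c\rho)\times([t-c^2\rho^2,t]\cap I)$, where $\rho=\rho(x,t)$ and $c$ is small. On it, $\rho$ and $R$ vary by bounded factors, and the geometry is uniformly bounded at scale $\rho$. Denote by $[\,\cdot\,]_l$ the parabolic H\"older norm $C^{l,1/2}$ on this cylinder, with space derivatives weighted by $\rho$ and time derivatives by $\rho^2$. For $a>2$, define
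\[
\|\beta\|_\cX=\sup R^{-a}\rho^{7/2}\,[\beta]_2,\qquad\|f\|_\cY=\sup R^{-a+5/4}\rho^{9/4}\,[\rho^2f]_0.
\]

\begin{proposition}\label{inverse}
The operator $L:\cX\to\cY$ has a linear right inverse with uniformly bounded norm in each of the following cases:
\begin{enumerate}[i)]
\item the outgoing case, on any interval $[t',\ep]$ with $t'>0$, and with $\beta(t')=0$;
\item the incoming case, on $[t_J,0)$ with $J$ large, if $T_\infty$ has no eigenvalue of modulus $2^{-a}$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\|f\|_\cY\le1$, so that $\rho|f|\lesssim R^{a-5/4}\rho^{-13/4}$. Since $\frac{13}2<7$,
\begin{equation}\label{source}
\int_{|t|\le s^2}\|e^{-\rho/s}\rho f\|^2dt\lesssim s^{2a}.
\end{equation}
We will find a solution of $L\beta=f$ whose $L^2$-norm is $\lesssim R^a$ on every time slice of every cylinder, and whose initial value obeys the bound defining $\cX$. This is enough, since the local Schauder estimates then give
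\[
[\beta]_2\lesssim R^a\rho^{-7/2}+R^{a-5/4}\rho^{-9/4}\lesssim R^a\rho^{-7/2}.
\]
In case i), the $L^2$-bound follows from \eqref{source} and Lemma \ref{energy} with $s=R(x,t)$.

In case ii), let $g_j\in H_{j+1}$ be the final value of the solution on $[t_j,t_{j+1}]$ with zero initial value. Then $\|g_j\|_H\lesssim s_j^a$ by \eqref{source}. We look for a sequence with
\begin{equation}\label{diff}
v_{j+1}=T_jv_j+g_j,\qquad\|v_j\|_H\lesssim s_j^a,\qquad j\geq J.
\end{equation}
Split $H=H^s\oplus H^u$ according to the spectrum of $T_\infty$ inside and outside the circle of radius $2^{-a}$. As $H^u$ is finite-dimensional, $H^s$ has a complement $F$ consisting of smooth compactly supported forms.

If every $T_j$ is replaced by $T_\infty$, a solution of \eqref{diff} is
\[
v_j=\sum_{J\le l<j}T_\infty^{j-1-l}g_l^s-\sum_{l\ge j}T_\infty^{j-1-l}g_l^u,
\]
and the homogeneous solutions are those with $v_J\in H^s$. Thus, there is a unique solution with $v_J\in F$, and its bound does not depend on $J$. By Lemma \ref{limit} and a Neumann series, the same holds for \eqref{diff} when $J$ is large.

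Let $\beta$ solve $L\beta=f$ with $\beta(t_J)=v_J$, so that $\beta(t_j)=v_j$ for all $j$. The form $v_J$ is supported where $\rho\approx s_J$, and $|\nabla^lv_J|\lesssim s_J^{a-7/2-l}$. If $R=R(x,t)\le s_J$, choose $j\ge J$ with $R\le s_j<2R$, and apply Lemma \ref{energy} from time $t_j$ with $s=s_j$. If $R>s_J$, apply it from time $t_J$ with $s=R$. In both cases, \eqref{source} and \eqref{diff} give the required $L^2$-bound.
\end{proof}

\section{Flows through the singularity}\label{SEx}
We can now correct the approximate solutions.

\begin{proposition}\label{exact}
Let $\f(t)$ be an approximate solution of order $b$, with $b+\frac52>\frac{23}2k$. After decreasing $\ep$, there are $a\in(\frac{23}2k,\,b+\frac52)$, a smooth family of 2-forms $\beta$ and a bounded vector field $\widetilde Y$ such that
\begin{equation}\label{betaest}
|\nabla^l\beta|\le C_l\,R^a\rho^{-7/2-l}\lesssim\rho^{9/4-l},\qquad l\ge0,
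\end{equation}
and $\widetilde\f=\f+d\beta$ is a family of $\G_2$-structures solving $\partial_t\widetilde\f=\Delta_{\widetilde\f}\widetilde\f+d\iota_{\widetilde Y}\widetilde\f$. In the outgoing case, $\beta\to0$ on $M^\circ$ as $t\to0$.
\end{proposition}
\begin{proof}
Choose $a$ in the given interval. In the incoming case, we avoid the discrete set excluded in Proposition \ref{inverse}, and we take $\ep=|t_J|$. By \eqref{weights},
\begin{equation}\label{gain}
R^a\lesssim\rho^{23/4}.
\end{equation}
Put $\widetilde Y=Y(d\beta)+\Xi$ and $K(\theta)=-\tau\star\theta-\iota_\Xi\theta$. By Lemma \ref{gauge} and a), it is sufficient to solve
\begin{equation}\label{fix}
L\beta=Q(d\beta)-f.
\end{equation}

If $\|\beta\|_\cX$ is small, then so is $[\beta]_2/\rho\lesssim\rho^{5/4}\|\beta\|_\cX$. By \eqref{gain},
\[
[\rho^2Q(d\beta)]_0\lesssim\rho^{-1}[\beta]_2^2\le R^{2a}\rho^{-8}\|\beta\|_\cX^2\lesssim R^{a}\rho^{-9/4}\|\beta\|_\cX^2.
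\]
In the same way,
\[
\|Q(d\beta)-Q(d\beta')\|_\cY\lesssim\left(\|\beta\|_\cX+\|\beta'\|_\cX\right)\|\beta-\beta'\|_\cX.
\]

Moreover, $\|f\|_\cY\to0$ as $\ep\to0$. Indeed, by c), the region $\{R\le\delta\}$ contributes at most $C\delta^{b+5/2-a}$. On $\{R\ge\delta\}$, the form $f$ and its space derivatives are Lipschitz in $t$, and they vanish at $t=0$ by d).

Proposition \ref{inverse} and the contraction principle now solve \eqref{fix} in a small ball of $\cX$, on $I$ in the incoming case and on every $[t',\ep]$ in the outgoing case. Equation \eqref{fix} is a quasilinear parabolic system whose leading coefficients are close to those of the heat operator. Hence, Schauder estimates on the cylinders give smoothness and \eqref{betaest}. In the outgoing case, we pass to a subsequential limit as $t'\to0$. The limit vanishes at $t=0$, since $\beta(t')=0$ and $\partial_t\beta$ is uniformly bounded. Finally, $|\widetilde Y|\lesssim\rho^{1/4}$.
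\end{proof}

\begin{proof}[Proof of the Main Theorem]
Take the manifolds of Proposition \ref{conifold}. On $M_1$, apply Proposition \ref{approx} with $\beta_0=0$ and $b=12k-4$. Since $k>3$, Proposition \ref{exact} applies. The resulting form $\beta$ has a limit $\beta_0$ on $M^\circ$ as $t\to0$, with $|\nabla^l\beta_0|\le C_l\,z^{(a-7/2-l)/3}$. Hence, $\widetilde\f(t)$ converges in $C^\infty_{\rm loc}(M^\circ)$ to the conifold structure
\[
\f_*=\f_0+d\left(\chi_0\,\omega[\Psi^-(r,0)/r]\right)+d\beta_0.
\]
On $M_2$ and on $M_3$, apply Proposition \ref{approx} with this $\beta_0$ and $b=a-\frac52$. As $a>\frac{23}2k$, Proposition \ref{exact} applies again. It gives solutions $\widetilde\f(t)$, $t>0$, with the same limit $\f_*$.

For all three solutions, b) and \eqref{betaest} give
\[
|\tau(\widetilde\f)|\lesssim\rho^{1/4},\qquad|\nabla^l(\widetilde\f-\f^{\rm ref})|\lesssim\rho^{5/4-l}.
\]
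The first estimate proves iii). The second shows that $|{\rm Rm}|\lesssim\rho^{-2}\le|t|^{-2k}$. It also shows that, in the coordinate $\xi=z/\lambda^3$, the forms $\lambda^{-3}\widetilde\f$ converge smoothly on compact sets to $\f_{\bU}$, which is not flat. This proves iv). Since $\{\rho\le\delta\}$ has diameter $O(\delta)$, we also get Gromov-Hausdorff convergence.

Let $\f_i(t)$ be the pull-back of $\widetilde\f(t)$ by the flow of $-\widetilde Y$, started at a fixed time $t_*\in I$. It solves the Laplacian flow. As $\widetilde Y$ is bounded in $C^\infty_{\rm loc}(M^\circ)$ up to $t=0$, each $x\in M^\circ$ lies at time $0$ on a unique trajectory. Let $\jmath_i(x)$ be the position of this trajectory at time $t_*$. Then $\jmath_i$ is an open embedding, and $\jmath_i^*\f_i(t)\to\f_*$ in $C^\infty_{\rm loc}$.

Along any trajectory, $|d\rho/dt|\lesssim1$. Hence, the trajectories which do not reach $M^\circ$ at time $0$ lie in $\{\rho\lesssim|t|\}$, whose volume tends to zero. Under the Laplacian flow, the volume form changes at the bounded rate $\frac13|\tau|^2$. It follows that $M_i\smallsetminus\jmath_i(M^\circ)$ has measure zero, which completes the proof of i).

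Finally, the families in ii) are continuous in $t$ with values in $C^\infty_{\rm loc}(M^\circ)$, and they solve the flow for $t\ne0$. The equation then shows that they are smooth across $t=0$.
\end{proof}

\appendix
\section{}\label{appendix}
We collect here the computations used in section $\S$\ref{SCpt}. Regard $T$ as the space of orthonormal pairs $(E_0,E_1)$ in $\R^4$, and complete a pair to an oriented orthonormal frame. Put $\eta=\langle dE_0,E_1\rangle$ and, for $j=2,3$, $\alpha_j=\langle dE_0,E_j\rangle$ and $\gamma_j=\langle dE_1,E_j\rangle$. The forms
\begin{align*}
\Omega_0&=\alpha_2\W\alpha_3+\gamma_2\W\gamma_3,&\Omega_1&=\alpha_2\W\alpha_3-\gamma_2\W\gamma_3,\\
\Omega_2&=\alpha_2\W\gamma_3+\gamma_2\W\alpha_3,&\Omega_3&=-\alpha_2\W\gamma_2-\alpha_3\W\gamma_3
\end{align*}
are well defined on $T$. Modulo $\langle dE_2,E_3\rangle$, we have $d\alpha_j=\eta\W\gamma_j$ and $d\gamma_j=-\eta\W\alpha_j$. Moreover, $d\eta=\Omega_3$ and $d\langle dE_2,E_3\rangle=-\Omega_0$. This gives the stated relations.

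If $S$ is a reflection of $\R^4$, the map
\[
(E_0,E_1,E_2,E_3)\mapsto(SE_1,-SE_0,SE_2,-SE_3)
\]
preserves $\eta$ and $\Omega_1$, and it changes the sign of $\Omega_0$. Hence, it changes $\mu$ into $-\mu$.

For the metric $d\vt^2+\sin^2\vt\,g_{S^3}$, we have $\varpi_{01}=\cos\vt\,\eta$ and $\varpi_{23}=\langle dE_2,E_3\rangle$. Thus
\[
\sigma=\sin\vt\,d\vt\W\eta+\tfrac12\sin^2\vt\,(\Omega_0+\Omega_1),\qquad\Theta=\Omega_0-d(\cos\vt\,\eta).
\]
Modulo exact forms, $s\sigma-\ell\Theta$ equals $(s\sin\vt\,d\vt-\cos\vt\,d\ell)\W\eta+\zeta\Omega_1+(\zeta-\ell)\Omega_0$. This gives \eqref{round}.

Consider now an edge of sign $+$, parametrized so that $h=1$ on it. Let $J\in S^2$ be the complex structure with $JE_0=E_1$ and $JE_2=E_3$, and put $y=\sqrt{2\zeta}\,E_0$. Then $(J,y)$ identifies $T\times(0,\infty)$ with $S^2\times(\R^4\smallsetminus\{0\})$. The form $\Omega_0-\Omega_3$ is the area form of $S^2$, and
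\[
2\zeta\,\eta=\langle dy,Jy\rangle,\qquad2\zeta\,\Omega_1=-|y|^2(\Omega_0-\Omega_3)-\langle(dJ)y\W dy\rangle.
\]
We can rewrite \eqref{so4} as
\[
\f=d\big((h\,d\nu-d\mu)\W\eta+\zeta\,\Omega_1+\mu\,(\Omega_0-\Omega_3)\big).
\]
By the edge conditions, $h\,d\nu-d\mu$ is $\zeta$ times a smooth 1-form in $(\zeta,\nu)$. Hence, $\f$ extends smoothly over $y=0$, where it equals
\[
d\nu\W(\Omega_0-\Omega_3)-h_\zeta\,d\nu\W d(\zeta\eta)+d(\zeta\Omega_1).
\]
This has the form considered in Lemma \ref{triple}, and $h_\zeta$ only rescales one member of the triple. Since it is positive for the model \eqref{round}, it is positive whenever $h_\zeta>0$.

Edges of sign $-$ reduce to this case by the diffeomorphism above. In either case, the completion is obtained by coning off the fibres of the equivariant map $T\to S^2$ with area form $\Omega_0\mp\Omega_3$, with $\sqrt\zeta$ as linear radial coordinate. In particular, it agrees with the smooth structure of $\Lambda^2_+S^4$ along both polar fibres.

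\end{document}
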